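\documentclass[12pt, reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{mathtools}
\usepackage{amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}
\newtheorem{nota}[theo]{Notation}

\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\bF}{\mathbb F}
\newcommand{\bN}{\mathbb N}
\newcommand{\bP}{\mathbb P}
\newcommand{\bfj}{\mathbf j}
\newcommand{\bfk}{\mathbf k}
\newcommand{\bft}{\mathbf t}
\newcommand{\Nef}{\mathrm{Nef}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Supp}{\mathrm{Supp}}

\title[Manin's conjecture for quartic del Pezzo surfaces]{An elementary proof of Manin's conjecture for rational curves on split quartic del Pezzo surfaces}
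\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Das, Lehmann, Tanimoto and Tosteson proved Manin's conjecture for rational curves on a split quartic del Pezzo surface over $\bF_q$, for large $q$ and after shrinking the nef cone. We give a short elementary proof of their theorem. It works for every $q$ and for the whole nef cone. The ingredients are (i) the splitting of rank two vector bundles on $\bP^1$, (ii) the divisor bound, and (iii) M\"obius inversion for divisors on $\bP^1$.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Manin's conjecture \cite{FMT89, BM90, Pey95} predicts an asymptotic formula for the number of rational points of bounded anticanonical height on a Fano variety over a global field. If the field is $\bF_q(t)$ and the variety $X$ is defined over $\bF_q$, then a rational point is a morphism $\bP^1 \to X$, and its logarithmic height is its anticanonical degree.

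For split quartic del Pezzo surfaces, Das, Lehmann, Tanimoto and Tosteson \cite[Theorem 1.2]{DLTT25} obtained the predicted formula for the curves whose classes lie in a subcone of the nef cone. The subcone depends on a parameter $\epsilon$, and they require $q^\epsilon > 2^{32}$. Their method, the homological sieve, computes part of the \'etale cohomology of the space of morphisms and bounds the rest. In this paper we count the morphisms directly.

\subsection{Main results}

Let $S$ be a smooth quartic del Pezzo surface over $k = \bF_q$ which is \emph{split}, meaning that $S$ and $S_{\overline k}$ have the same Picard rank. For a curve class $\alpha$ put $h(\alpha) = -K_S.\alpha$. If $\alpha$ is integral, let $M_\alpha(k)$ be the set of $k$-morphisms $\varphi : \bP^1 \to S$ with $\varphi_*[\bP^1] = \alpha$. For a cone $\cC \subset \Nef_1(S)$ with set of integral classes $\cC_{\mathbb Z}$, the counting function is
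\[
N^{\cC}(d) = \sum_{\alpha \in \cC_{\mathbb Z},\ h(\alpha) \leq d} \# M_\alpha(k).
\]
Peyre's constants are $\alpha(-K_S, \cC) = 6 \operatorname{Vol}\{\beta \in \cC \mid h(\beta) \leq 1\}$, where the lattice of integral classes has covolume $1$, and
\[
\tau_{-K_S}(S) = q^2 (1-q^{-1})^{-6} \prod_{c \in |\bP^1|} (1-q^{-|c|})^6 \, \frac{\#S(\bF_{q^{|c|}})}{q^{2|c|}}.
\]
Here $c$ runs over the closed points of $\bP^1$ and $|c|$ is the degree of $c$.

\begin{theo} \label{theo:manin}
Let $q$ be any prime power and let $S$ be a split quartic del Pezzo surface over $\bF_q$. Let $\cC \subset \Nef_1(S)$ be a finite union of rational polyhedral cones, with non-empty interior. Then, as $d \to \infty$,
\[
N^{\cC}(d) \sim (1-q^{-1})^{-1} \alpha(-K_S, \cC)\, \tau_{-K_S}(S)\, q^d d^5 .
\]
\end{theo}

The only morphisms whose class is not nef are the non-constant maps to the sixteen lines. So the case $\cC = \Nef_1(S)$ is Manin's conjecture for $S$ over $\bF_q(t)$, with the lines as the exceptional set.

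We deduce Theorem \ref{theo:manin} from an estimate for a single class. Fix a presentation of $S$ as a blow-up of $\bP^1 \times \bP^1$, and let $F_0, F_0'$ be the pullbacks of the two rulings. For $\alpha \in \Nef_1(S)$ define
\begin{equation} \label{eq:ell}
\ell(\alpha) = \min \Big\{ |(K_S + 2F_0).\alpha|,\ |(K_S + 2F_0').\alpha|,\ \min_{E \subset S \text{ a line}} E.\alpha \Big\}.
\end{equation}
This function is non-negative, rational, homogeneous, continuous and piecewise linear. It is positive away from $18$ hyperplanes, hence on a dense open subcone of $\Nef_1(S)$. In the basis given by the blow-up it depends neither on $q$ nor on $S$.

\begin{theo} \label{theo:class}
Let $\alpha$ be an integral nef class on $S$ and write $h = h(\alpha)$. Then $\#M_\alpha(k) = O_q(q^h)$, and for every $\eta > 0$ we have
\[
\# M_\alpha(k) = \tau_{-K_S}(S)\, q^{h} + O_{q,\eta}\big(q^{h - \ell(\alpha)/2 + \eta h}\big).
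\]
\end{theo}

The cone $\Nef_1(S)_{\ell,\epsilon} = \{\alpha \in \Nef_1(S) \mid \ell(\alpha) \geq \epsilon h(\alpha)\}$ satisfies the hypothesis of Theorem \ref{theo:manin} for all small rational $\epsilon > 0$. Thus we recover the theorem of \cite{DLTT25}, with no condition relating $q$ to $\epsilon$.

\begin{coro}[{cf.\ \cite[Theorem 1.2]{DLTT25}}] \label{coro:dltt}
For every sufficiently small rational $\epsilon > 0$, every $q$, and every split quartic del Pezzo surface $S$ over $\bF_q$, we have
\[
N^{\Nef_1(S)_{\ell,\epsilon}}(d) \sim (1-q^{-1})^{-1} \alpha(-K_S, \Nef_1(S)_{\ell,\epsilon})\, \tau_{-K_S}(S)\, q^d d^5 .
\]
\end{coro}

\begin{rema}
Theorem \ref{theo:manin} applies equally to the cones defined by the function $\ell$ constructed in \cite{DLTT25}, which differs from \eqref{eq:ell}. With the choice \eqref{eq:ell} we also get a power saving. Indeed, summing Theorem \ref{theo:class} shows that the count in Corollary \ref{coro:dltt} is $\tau_{-K_S}(S) \sum_\alpha q^{h(\alpha)} + O(q^{(1-\kappa)d})$ for any $\kappa < \epsilon/2$, where $\alpha$ runs over the integral classes of degree at most $d$ in the cone.
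\end{rema}

\subsection{A sketch of the proof}

Write $S$ as the blow-up of $\bP^1 \times \bP^1$ at four points $(p_i, p_i')$. A curve of class $\alpha$ is a pair of maps $f, f' : \bP^1 \to \bP^1$ of given degrees $a, a'$ such that the common part of the divisors $f^*p_i$ and $f'^*p_i'$ has a given degree $k_i$. By M\"obius inversion, $\#M_\alpha(k)$ is a weighted sum of products $n_a(v)\, n'_{a'}(v)$. Here $v = (v_1, \dotsc, v_4)$ is a tuple of effective divisors, $n_a(v)$ counts the maps $f$ with $v_i \leq f^*p_i$ for all $i$, and $n'_{a'}(v)$ does the same for $f'$.

The maps counted by $n_a(v)$ come from sections of a rank two bundle on $\bP^1$, and $n_a(v)$ is close to its expected value unless this bundle is very unbalanced. An unbalanced bundle has a section of small degree. There are few such sections, and by the divisor bound each one belongs to few tuples $v$. So $n_a(v)$ has its expected value on average (Proposition \ref{prop:average}). It also satisfies a pointwise upper bound (Lemma \ref{lemm:pointwise}). Using the average for one factor and the upper bound for the other, we can replace both factors by their expected values. What remains is a coefficient of an Euler product, and this gives Peyre's constant.

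\subsection{Comparison to \texorpdfstring{\cite{DLTT25}}{[DLTT25]}}

We follow \cite{DLTT25} in choosing a contraction to $\bP^1 \times \bP^1$ adapted to $\alpha$, in sorting curves by their intersections with the exceptional divisors, and in extracting the constant from a series in four variables. The bound $\#M_\alpha(k) = O(q^h)$, and its use for the classes outside the shrunken cone, are also due to them. We reprove what we need of this.

The difference lies in the treatment of divisors which impose dependent conditions. In \cite{DLTT25} only the dimension of this locus is bounded, and the authors explain that the difficulty of counting its points is one of their main reasons for passing to cohomology. The proof of Proposition \ref{prop:average} counts such divisors directly. We therefore need no bar complexes, simplicial schemes, cohomology of configuration spaces, Deligne's estimates or Betti number bounds, and no results on the geometry of the moduli spaces. The paper \cite{DLTT25} also contains a separate theorem over $\mathbb C$ on the Cohen--Jones--Segal conjecture, which we do not address.

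\subsection{Open questions}

Theorem \ref{theo:class} gives no asymptotic formula along some ample rays. For example, $\ell(-K_S) = 0$ for every choice of $F_0, F_0'$. These rays do not affect Theorem \ref{theo:manin}, but we do not know whether $q^{-4m}\#M_{-mK_S}(k)$ tends to $\tau_{-K_S}(S)$.

\subsection{Related works}

\subsubsection{Number fields}

Proposition \ref{prop:average} is a function field version of a classical level of distribution estimate. The idea of averaging the shortest vector over a family of congruence lattices is taken from Daniel \cite{Dan99}; see Heath-Brown \cite{HB03} for four linear forms. De la Bret\`eche and Browning \cite{BB11} proved Manin's conjecture for one non-split quartic del Pezzo surface over $\mathbb Q$ using lattices and two complementary conic fibrations. As they do, we work with whichever fibration gives the smaller height. Conic bundles and lattices are also used in \cite{BS19, HBL25}.

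\subsubsection{Function fields}

The homological sieve is surveyed in \cite{Tan26a}. Tanimoto applied it to del Pezzo surfaces of other degrees \cite{Tan25} and to certain quartic del Pezzo fibrations \cite{Tan26b}. Feng and Hase-Liu extended \cite{DLTT25} to curves of higher genus by the same method; see the account in \cite[Section 1.3]{Tan26b}. Upper bounds in low degree are proved in \cite{GH24}. The work closest to ours in method is that of Bernert, Faisant and Glas \cite{BFG26}. They treat split \emph{quintic} del Pezzo surfaces for all $q$, by passing to the universal torsor and showing that certain vector bundles are balanced on average.

\section{Preliminaries}

\noindent
{\bf Notation}: We write $B = \bP^1_k$ for the domain of our maps, and $\bN = \{0,1,2,\dotsc\}$. Throughout, $\eta > 0$ is arbitrarily small, and we freely replace a fixed multiple of $\eta$ by $\eta$. Implied constants depend only on $q$, on $\eta$ when it appears, and in Section \ref{subsec:proofs} on $\cC$.

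\subsection{Divisors}

All divisors on $B$ are effective and defined over $k$. We write $|D|$ for the degree of $D$. The zeta function of $B$ is
\begin{equation} \label{eq:zeta}
Z_B(t) = \sum_D t^{|D|} = \prod_{c \in |B|} (1-t^{|c|})^{-1} = \sum_{n \geq 0} \frac{q^{n+1}-1}{q-1}\, t^n = \frac{1}{(1-t)(1-qt)},
\end{equation}
where $|t| < q^{-1}$. The M\"obius function $\mu(D)$ is $(-1)^r$ if $D$ is a sum of $r$ distinct closed points, and $0$ otherwise. The sum $\sum_{D' \leq D} \mu(D')$ is $1$ if $D = 0$, and $0$ otherwise.

Let $\sigma_0(D)$ be the number of divisors $D' \leq D$. We have the \emph{divisor bound}
\begin{equation} \label{eq:divisorbound}
\sigma_0(D) \ll q^{\eta |D|}.
\end{equation}
Indeed, if $D = \sum m_c c$, then $\sigma_0(D) q^{-\eta|D|} = \prod_c (m_c+1) q^{-\eta m_c |c|}$. The factors with $q^{\eta|c|} \geq 2$ are at most $1$, and each of the finitely many others is bounded.

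A \emph{tuple} is a quadruple $v = (v_1, \dotsc, v_4)$ of divisors. Tuples are added and ordered componentwise. We put
\[
\deg v = (|v_1|, \dotsc, |v_4|), \quad |v| = \sum_i |v_i|, \quad \mu(v) = \prod_i \mu(v_i), \quad \sigma_0(v) = \prod_i \sigma_0(v_i).
\]
For $\bfj \in \bN^4$ we write $|\bfj| = \sum_i j_i$. By \eqref{eq:zeta} there are $O(q^{|\bfj|})$ tuples of degree $\bfj$. We call $v$ \emph{disjoint} if the $v_i$ have pairwise disjoint supports, and we write $\Supp(v)$ for the union of the supports.

\subsection{Sections of rank two bundles}

By the Birkhoff--Grothendieck theorem, which holds over any field \cite{HM82}, every vector bundle on $B$ is a direct sum of line bundles $\cO(b)$.

\begin{lemm} \label{lemm:sections}
Let $\cG$ be a rank two bundle on $B$, and let $r$ be an integer with $H^0(\cG(-r)) = 0$. Then for $0 \leq \eta \leq 1$ we have
\[
\big| (\#H^0(\cG) - 1) - q^{\deg \cG + 2} \big| \leq q^{(1+\eta) r}.
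\]
\end{lemm}

\begin{proof}
Write $\cG = \cO(b) \oplus \cO(b')$ with $b \leq b' \leq r-1$. If $r \leq 0$, then $H^0(\cG) = 0$ and the left side is $q^{b+b'+2} \leq q^{2r} \leq q^{(1+\eta)r}$. Suppose that $r > 0$. If $b \geq -1$, the left side is $1$. If $b \leq -2$, then $\#H^0(\cG) - 1$ and $q^{b+b'+2}$ both lie in $[0, q^r]$.
\end{proof}

\section{Rational curves on del Pezzo surfaces}

We use the following classical facts (see \cite[Chapter IV]{Man86}). The split surface $S$ is the blow-up of $\bP^1 \times \bP^1$ at four $k$-points. Its only integral curves of negative self-intersection are its sixteen lines, and a class is nef if and only if it is non-negative on all of them. Contracting disjoint lines on a del Pezzo surface gives a del Pezzo surface. A split del Pezzo surface of degree $8$ over $k$ is either $\bP^1 \times \bP^1$ or the blow-up of $\bP^2$ at a point.

\subsection{Nef cone}

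\begin{nota} \label{nota:model}
A \emph{model} of $S$ is a blow-up morphism $\rho : S \to \bP^1 \times \bP^1$ with four $k$-points $(p_i, p_i')$ as its centers. The $p_i$ are distinct, and so are the $p_i'$, since no curve on $S$ has self-intersection below $-1$. The pullbacks $F, F'$ of the rulings and the exceptional curves $E_1, \dotsc, E_4$ form a basis of $\Pic(S)$. We have $-K_S = 2F + 2F' - \sum_i E_i$, and $F - E_i$ and $F' - E_i$ are classes of lines. Given a class $\alpha$, we put
\[
a = F.\alpha, \qquad a' = F'.\alpha, \qquad k_i = E_i.\alpha, \qquad \bfk = (k_1, \dotsc, k_4),
\]
so that $h = h(\alpha) = 2a + 2a' - |\bfk|$.
\end{nota}

\begin{prop} \label{prop:model}
For every nef class $\alpha$ there is a model in which, for all $i$,
\begin{equation} \label{eq:margins}
\min\{ 2a - |\bfk|,\ 2a' - |\bfk|,\ k_i,\ a - k_i,\ a' - k_i \} \geq \ell(\alpha).
\end{equation}
In this model $2a$, $2a'$ and $|\bfk| + \ell(\alpha)$ are all at most $h$.
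\end{prop}

\begin{proof}
Given a model with rulings $(F, F')$, put $G = -K_S - F'$. We claim that there is a model with rulings $(F, G)$. Contract the four disjoint lines of classes $F - E_i$ to obtain a split del Pezzo surface $Y$ of degree $8$. The classes $F$ and $G$ are orthogonal to these lines, and $F^2 = G^2 = 0$, $F.G = 1$. Hence they form a basis of $\Pic(Y)$, and this lattice is even. So $Y \cong \bP^1 \times \bP^1$. Its rulings are its only classes of square $0$ and anticanonical degree $2$, so they are $F$ and $G$. This proves the claim.

By symmetry we may also replace $F$ by $-K_S - F$. These two operations change the signs of $K_S + 2F'$ and of $K_S + 2F$ respectively. Starting from $(F_0, F_0')$, we can therefore reach a model in which
\[
2a - |\bfk| = h - 2a' = |(K_S + 2F_0').\alpha|, \qquad 2a' - |\bfk| = h - 2a = |(K_S + 2F_0).\alpha|.
\]
The other three terms in \eqref{eq:margins} are intersections of $\alpha$ with lines, so \eqref{eq:margins} holds. The last display also gives $2a' \leq h$ and $|\bfk| + \ell(\alpha) \leq 2a \leq h$.
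\end{proof}

\subsection{Rational curves}

Fix a model. For a non-constant morphism $(f, f') : B \to \bP^1 \times \bP^1$, let $g(f,f')$ be the tuple whose $i$th entry is the scheme-theoretic intersection $f^{-1}(p_i) \cap f'^{-1}(p_i')$.

\begin{lemm} \label{lemm:param}
Let $\alpha \neq 0$ be an integral nef class. Composition with $\rho$ identifies $M_\alpha(k)$ with the set of pairs of morphisms $f, f' : B \to \bP^1$ of degrees $a, a'$ such that $\deg g(f,f') = \bfk$.
\end{lemm}

\begin{proof}
Since $0 \leq k_i \leq a$ and $\alpha \neq 0$, we have $(a,a') \neq (0,0)$. A non-constant morphism $(f,f')$ lifts uniquely to a morphism $\varphi : B \to S$. As $E_i$ is the scheme-theoretic preimage of $(p_i, p_i')$, the $i$th entry of $g(f,f')$ is $\varphi^*E_i$. Finally, the class of $\varphi$ is determined by the degrees of the pullbacks of $F$, $F'$ and the $E_i$.
\end{proof}

\section{Maps to the projective line with incidence conditions} \label{sec:maps}

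Fix distinct points $p_1, \dotsc, p_4 \in \bP^1(k)$, cut out by linear forms $L_1, \dotsc, L_4$ on $k^2$. For $a \in \bN$ and a tuple $v$, let $n_a(v)$ be the number of morphisms $f : B \to \bP^1$ of degree $a$ such that $f^{-1}(p_i)$ contains $v_i$ as a subscheme for every $i$. We will compare $n_a(v)$ with
\[
\nu_a(v) = (1-q^{-2})\, \theta(v)\, q^{2a+1-|v|},
\]
where
\[
\theta(v) = \begin{cases} \prod_{c \in \Supp(v)} (1+q^{-|c|})^{-1} & \text{if $v$ is disjoint,} \\ 0 & \text{otherwise.} \end{cases}
\]
If $v$ is not disjoint, then $n_a(v) = \nu_a(v) = 0$. If $v$ is disjoint, define
\[
\cE_v = \ker \Big( \cO^{\oplus 2} \to \bigoplus_i \cO_{v_i}, \quad s \mapsto (L_i(s)|_{v_i})_i \Big).
\]
The map is surjective, so $\cE_v$ is a rank two bundle of degree $-|v|$. A morphism of degree $a$ is a nowhere vanishing section of $\cO(a)^{\oplus 2}$ up to scalars. Hence $(q-1) n_a(v)$ is the number of $s \in H^0(\cE_v(a))$ which vanish nowhere as sections of $\cO(a)^{\oplus 2}$.

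\subsection{Pointwise estimates}

\begin{lemm} \label{lemm:pointwise}
For all $a$ and $v$ we have $n_a(v) \ll 1 + q^{2a - |v|}$.
\end{lemm}

\begin{proof}
If $n_a(v) \neq 0$, then $\cE_v(a)$ has a nowhere vanishing section. This gives an exact sequence $0 \to \cO \to \cE_v(a) \to \cO(2a - |v|) \to 0$, so $h^0(\cE_v(a)) \leq 1 + \max\{0, 2a - |v| + 1\}$.
\end{proof}

For disjoint $v$, let $\lambda(v)$ be the least integer $b$ with $H^0(\cE_v(b)) \neq 0$. Since $\cE_v$ is contained in $\cO^{\oplus 2}$ and splits, we have $0 \leq \lambda(v) \leq |v|/2$.

\begin{lemm} \label{lemm:primitive}
For disjoint $v$ we have $|n_a(v) - \nu_a(v)| \ll q^{a - \lambda(v) + \eta(a + |v|)}$.
\end{lemm}

\begin{proof}
For a reduced divisor $e$, let $\cG_e \subset \cE_v(a)$ be the subsheaf of sections which vanish along $e$ as sections of $\cO(a)^{\oplus 2}$. M\"obius inversion over the zero divisor of a non-zero section gives
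\begin{equation} \label{eq:primitive}
(q-1)\, n_a(v) = \sum_e \mu(e) \big( \#H^0(\cG_e) - 1 \big).
\end{equation}
Write $e = e_1 + e_2$, with $e_1$ supported in $\Supp(v)$ and $e_2$ supported outside it. At a point of $e_1$, a local section of $\cE_v(a)$ already takes its value in a line $L_i = 0$, so vanishing is one further linear condition over the residue field. At a point of $e_2$ it is two conditions. Thus
\[
\deg \cG_e = 2a - |v| - |e_1| - 2|e_2|, \qquad \cG_e \subset \cE_v(a) \otimes \cO(-e_2) \cong \cE_v(a - |e_2|).
\]
By the inclusion, Lemma \ref{lemm:sections} applies to $\cG_e$ with $r = a - |e_2| - \lambda(v) + 1$. We insert this in \eqref{eq:primitive}. The main terms add up to
\[
q^{2a+2-|v|} \prod_{c \in \Supp(v)} (1 - q^{-|c|}) \prod_{c \notin \Supp(v)} (1 - q^{-2|c|}) = \frac{q^{2a+2-|v|}\, \theta(v)}{Z_B(q^{-2})} = (q-1)\, \nu_a(v).
\]
The errors add up to at most
\[
\sum_{e_1, e_2} q^{(1+\eta)(a - |e_2| - \lambda(v) + 1)} \leq \sigma_0(v)\, Z_B(q^{-1-\eta})\, q^{(1+\eta)(a - \lambda(v) + 1)}.
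\]
We conclude using \eqref{eq:divisorbound} and $\lambda(v) \geq 0$.
\end{proof}

\subsection{An estimate on average}

\begin{prop} \label{prop:average}
Let $\bfj \in \bN^4$ and put $J = \max\{|\bfj|/2, j_1, \dotsc, j_4\}$. Then
\[
\sum_{\deg v = \bfj} |n_a(v) - \nu_a(v)| \ll q^{a + J + \eta(a + |\bfj|)}.
\]
\end{prop}

\begin{proof}
Fix an integer $b$ with $0 \leq b \leq |\bfj|/2$. We count the disjoint tuples $v$ of degree $\bfj$ with $\lambda(v) = b$. For each of them there is a non-zero $s \in H^0(\cO(b)^{\oplus 2})$ such that $L_i(s)$ vanishes along $v_i$ for every $i$. We choose $s$ first and $v$ second.
\begin{itemize}
\item There are at most $q^{2b+2}$ sections $s$ with all $L_i(s) \neq 0$. For each of them, the conditions $v_i \leq \operatorname{div} L_i(s)$ leave $O(q^{\eta b})$ choices of $v$, by \eqref{eq:divisorbound}.
\item For each $i$ there are at most $q^{b+1}$ non-zero sections $s$ with $L_i(s) = 0$. The other three forms are non-zero on such an $s$. So there are $O(q^{j_i})$ choices of $v_i$, and $O(q^{\eta b})$ choices of the other entries of $v$.
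\end{itemize}
Since $b \leq J$ and $j_i \leq J$, there are $O(q^{b + J + \eta b})$ tuples in total. By Lemma \ref{lemm:primitive}, each contributes $O(q^{a - b + \eta(a + |\bfj|)})$. Summing over the $O(q^{\eta|\bfj|})$ values of $b$ gives the result.
\end{proof}

\section{Manin's conjecture}

Let $\alpha \neq 0$ be an integral nef class and write $\ell = \ell(\alpha)$. Until Section \ref{subsec:proofs} we fix a model as in Proposition \ref{prop:model} and use Notation \ref{nota:model}. Let $n_a(v)$ and $n'_{a'}(v)$ be the counting functions of Section \ref{sec:maps} for the points $p_i$ and $p_i'$ respectively. Their product is the number of pairs $(f,f')$ of degrees $(a,a')$ with $v \leq g(f,f')$.

\subsection{Upper bounds}

\begin{lemm} \label{lemm:upper}
We have $\#M_\alpha(k) \ll q^h$.
\end{lemm}

\begin{proof}
Both $2a$ and $2a'$ are at least $|\bfk|$. So Lemmas \ref{lemm:param} and \ref{lemm:pointwise} give
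\[
\#M_\alpha(k) \leq \sum_{\deg v = \bfk} n_a(v)\, n'_{a'}(v) \ll q^{|\bfk|} \cdot q^{2a - |\bfk|} \cdot q^{2a' - |\bfk|} = q^h. \qedhere
\]
\end{proof}

\subsection{Counting curves via M\"obius inversion}

For a tuple $v$ define
\[
\mu_{\bfk}(v) = \sum_{w \leq v,\ \deg w = \bfk} \mu(v - w).
\]
Then $|\mu_{\bfk}(v)| \leq \sigma_0(v)$, and $\mu_{\bfk}(v) = 0$ unless $|v_i| \geq k_i$ for all $i$. For any tuple $g$, the sum
\[
\sum_{v \leq g} \mu_{\bfk}(v) = \sum_{w \leq g,\ \deg w = \bfk} \ \sum_{u \leq g - w} \mu(u)
\]
is $1$ if $\deg g = \bfk$, and $0$ otherwise. Lemma \ref{lemm:param} therefore gives the exact formula
\begin{equation} \label{eq:exact}
\#M_\alpha(k) = \sum_v \mu_{\bfk}(v)\, n_a(v)\, n'_{a'}(v).
\end{equation}

\begin{prop} \label{prop:replace}
If $\ell \geq 1$, then
\[
\#M_\alpha(k) = \sum_v \mu_{\bfk}(v)\, \nu_a(v)\, \nu_{a'}(v) + O(q^{h - \ell/2 + \eta h}).
\]
\end{prop}

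\begin{proof}
We compare this sum with \eqref{eq:exact} in two ranges.

\emph{The terms with $|v| > |\bfk| + \ell$.} Here $n'_{a'}(v) \ll q^{2a' - |\bfk| - \ell}$ by Lemma \ref{lemm:pointwise}, because this exponent is non-negative by \eqref{eq:margins}. Since $a \geq \ell \geq 1$, each of the $O(q^{2a})$ maps $f$ of degree $a$ defines a tuple $f^*p = (f^*p_i)_i$ of total degree $4a$. By \eqref{eq:divisorbound},
\[
\sum_v |\mu_{\bfk}(v)|\, n_a(v) = \sum_f \sum_{v \leq f^*p} |\mu_{\bfk}(v)| \leq \sum_f \sigma_0(f^*p)^2 \ll q^{2a + \eta h}.
\]
So these terms contribute $O(q^{h - \ell + \eta h})$ to \eqref{eq:exact}. There are $O(q^{(1+\eta)m})$ tuples with $|v| = m$. Hence the contribution of this range to the other sum is
\[
\ll \sum_{m > |\bfk| + \ell} q^{(1+2\eta) m}\, q^{2a + 2a' - 2m} \ll q^{h - \ell + 2\eta h}.
\]

\emph{The terms with $|v| \leq |\bfk| + \ell$.} Fix $\bfj$ with $j_i \geq k_i$ for all $i$ and with $r := |\bfj| - |\bfk| \leq \ell$. By \eqref{eq:margins} we have $|\bfj| \leq 2a' \leq h$, and the number $J$ of Proposition \ref{prop:average} satisfies
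\[
J \leq \max\{|\bfk|/2, k_1, \dotsc, k_4\} + r \leq \min\{a, a'\} - \ell/2 + r.
\]
For $v$ of degree $\bfj$ we have $n'_{a'}(v) \ll q^{2a' - |\bfj|}$ by Lemma \ref{lemm:pointwise}, and $\nu_a(v) \ll q^{2a - |\bfj|}$ by definition. Now write
\[
n_a n'_{a'} - \nu_a \nu_{a'} = (n_a - \nu_a)\, n'_{a'} + \nu_a\, (n'_{a'} - \nu_{a'})
\]
and apply Proposition \ref{prop:average} to each difference. We obtain
\[
\sum_{\deg v = \bfj} |n_a(v) n'_{a'}(v) - \nu_a(v) \nu_{a'}(v)| \ll q^{2a + 2a' - |\bfj| - \ell/2 + r + \eta h} = q^{h - \ell/2 + \eta h}.
\]
There are at most $(h+1)^4$ choices of $\bfj$, and $|\mu_{\bfk}(v)| \ll q^{\eta h}$ in this range. This completes the proof.
\end{proof}

\subsection{Peyre's constant}

\begin{prop} \label{prop:constant}
We have $\sum_v \mu_{\bfk}(v)\, \nu_a(v)\, \nu_{a'}(v) = \tau_{-K_S}(S)\, q^h + O(q^{h - \ell/2 + \eta h})$.
\end{prop}

\begin{proof}
Since $2a + 2a' = h + |\bfk|$, the sum equals $q^{h+2} (1-q^{-2})^2 A_{\bfk}$, where $A_{\bfk}$ is the coefficient of $\bft^{\bfk} = t_1^{k_1} \dotsm t_4^{k_4}$ in
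\[
\mathsf Z(\bft) = \sum_{w, u} \mu(u)\, \theta(w+u)^2\, q^{-|w| - 2|u|}\, \bft^{\deg w}.
\]
This sum over pairs of tuples converges absolutely for $|t_i| < 1$, and its terms are multiplicative. For a closed point $c$ put $x = q^{-|c|}$ and $y_i = (t_i/q)^{|c|}$. In a non-zero term, $c$ occurs in $w_i + u_i$ for at most one $i$. So the Euler factor at $c$ is
\[
\mathsf Z_c = 1 + \frac{1}{(1+x)^2} \sum_{i=1}^4 \left( \frac{1-x^2}{1-y_i} - 1 \right) = 1 + \frac{1}{(1+x)^2} \sum_{i=1}^4 \frac{y_i - x^2}{1-y_i}.
\]
Put $H_c = \mathsf Z_c \prod_i (1-y_i)$. This is a polynomial in $y_1, \dotsc, y_4$, of degree at most one in each variable and with bounded coefficients. Its constant term is $1 - 4x^2(1+x)^{-2}$, and the coefficient of each $y_i$ is $(1+3x^2)(1+x)^{-2} - 1 = O(x)$.

Let $\delta = 1/2 - \eta > 0$. When $|t_i| = q^\delta$ we have $|y_i| = x^{1-\delta}$, so the absolute values of the terms of $H_c - 1$ add up to $O(x^{2-2\delta}) = O(q^{-(1+2\eta)|c|})$. This is summable over $c$. Hence $H = \prod_c H_c = \sum_{\bfj} b_{\bfj} \bft^{\bfj}$ satisfies
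\begin{equation} \label{eq:coefficients}
\sum_{\bfj} |b_{\bfj}|\, q^{\delta |\bfj|} \ll 1.
\end{equation}
We have $\mathsf Z(\bft) = H(\bft) \prod_i Z_B(t_i/q)$, so \eqref{eq:zeta} gives
\[
A_{\bfk} = (1-q^{-1})^{-4} \sum_{\bfj} b_{\bfj} \prod_{i=1}^4 \max\{0, 1 - q^{j_i - k_i - 1}\}.
\]
As $k_i \geq \ell$, the last product differs from $1$ by at most $\sum_i \min\{1, q^{j_i - k_i}\} \leq 4 q^{\delta(|\bfj| - \ell)}$. By \eqref{eq:coefficients} it follows that
\[
A_{\bfk} = (1-q^{-1})^{-4} H(1,1,1,1) + O(q^{-\delta \ell}),
\]
and $q^{-\delta\ell} \leq q^{-\ell/2 + \eta h}$.

At $\bft = (1,1,1,1)$ we have $y_i = x$, and so
\[
H_c = (1-x)^4 \left( 1 + \frac{4x}{(1+x)^2} \right) = \frac{(1-x)^6 (1 + 6x + x^2)}{(1-x^2)^2}.
\]
The blow-up description of $S$ shows that $1 + 6x + x^2 = q^{-2|c|}\, \#S(\bF_{q^{|c|}})$. By \eqref{eq:zeta} we have $\prod_c (1-x^2) = (1-q^{-1})(1-q^{-2})$. Therefore
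\[
q^2 (1-q^{-2})^2 (1-q^{-1})^{-4} H(1,1,1,1) = \tau_{-K_S}(S). \qedhere
\]
\end{proof}

\subsection{The proofs of the main theorems} \label{subsec:proofs}

\begin{proof}[Proof of Theorem \ref{theo:class}]
The upper bound is Lemma \ref{lemm:upper} for $\alpha \neq 0$, and $M_0(k) = S(k)$. If $\ell(\alpha) = 0$, the second assertion follows from the upper bound. Otherwise the integer $\ell(\alpha)$ is at least $1$, and we combine Propositions \ref{prop:replace} and \ref{prop:constant}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:manin}]
Write $\tau = \tau_{-K_S}(S)$, and let $\cC_m$ be the set of $\alpha \in \cC_{\mathbb Z}$ with $h(\alpha) = m \geq 1$. Since $h$ takes the value $1$ on a line, it is one coordinate of an integral coordinate system on $N_1(S) \cong \mathbb R^6$. Since $-K_S$ is ample, the slice $\cC \cap \{h = 1\}$ is a finite union of bounded polytopes. Its volume in the other five coordinates is $\alpha(-K_S, \cC)$. Counting lattice points in its dilates gives
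\[
\#\cC_m = \alpha(-K_S, \cC)\, m^5 + O(m^4).
\]

Fix $\epsilon > 0$. None of the $18$ integral linear forms in \eqref{eq:ell} is proportional to $h$, so each takes any given value at $O(m^4)$ points of $\cC_m$. Hence only $O(\epsilon m^5 + m^4)$ classes in $\cC_m$ have $\ell(\alpha) < \epsilon m$. To these we apply the upper bound of Theorem \ref{theo:class}. To the others we apply the asymptotic formula with $\eta = \epsilon/4$. This gives
\[
\sum_{\alpha \in \cC_m} \big| q^{-m}\, \#M_\alpha(k) - \tau \big| = O(\epsilon m^5 + m^4) + O_\epsilon(m^5 q^{-\epsilon m/4}),
\]
where the first implied constant does not depend on $\epsilon$. Letting $m \to \infty$ and then $\epsilon \to 0$, we see that the left side is $o(m^5)$. Thus
\[
\sum_{\alpha \in \cC_m} \#M_\alpha(k) \sim \alpha(-K_S, \cC)\, \tau\, q^m m^5 .
\]
The theorem follows, because $\sum_{m \leq d} q^m m^5 \sim (1-q^{-1})^{-1} q^d d^5$.
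\end{proof}

\end{document}
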